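\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Self-affine sets above the volume threshold]
{Self-affine sets above the volume threshold: interior points for almost every matrix}
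\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a contracting $d\times d$ real matrix with a cyclic vector $u$, and let $A_M$ be the attractor of the maps $v\mapsto Mv\pm u$. This set is null when $|\det M|<1/2$. We prove the following in every dimension.
\begin{itemize}
\item For almost every $M$ with $|\det M|>1/2$, the set $A_M$ has non-empty interior and its natural measure has a H\"older continuous density. The corresponding statement holds for arbitrary digits and weights.
\item For almost every tuple of diagonal contractions with $\sum|\det M_j|>1$, the attractor of the maps $v\mapsto M_jv+u_j$ has non-empty interior, provided that no two of the $u_j$ share a coordinate.
\end{itemize}
Both thresholds are sharp.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $M$ be a real $d\times d$ matrix which is \emph{contracting}, that is, has spectral radius less than $1$. For $u\in\R^d$ put
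\[
T_-(v)=Mv-u\quad\text{and}\quad T_+(v)=Mv+u .
\]
The attractor of this iterated function system (IFS) is
\[
A_M=\Bigl\{\sum_{j\ge0}a_jM^ju : a_j=\pm1\Bigr\}.
\]
It lies in a proper subspace unless $u$ is cyclic for $M$, so we assume that $u$ is cyclic. Two cyclic vectors differ by an invertible polynomial in $M$. Hence, up to a linear isomorphism, $A_M$ does not depend on $u$.

When does $A_M$ have interior points? Comparing volumes in $A_M=T_-(A_M)\cup T_+(A_M)$ shows that $A_M$ is null if $|\det M|<1/2$. For $d=2$, Hare and Sidorov \cite{HS2} showed that the interior is non-empty when both eigenvalues exceed $2^{-1/4}$ in modulus, with better constants for real eigenvalues; see also \cite{DJK,HS1,Baker}. For general $d$ they proved that $|\det M|\ge2^{-1/d}$ is sufficient \cite{HS3}.

Shmerkin \cite{Sh06} had earlier studied planar diagonal matrices with positive entries. He stated the expectation that $\det M>1/2$ should give positive area, and even interior points, and he proved this for almost all parameters in part of that region. Our main result is that, for almost every matrix in every dimension, volume is the only obstruction.

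\begin{thm}\label{thm:interior}
For Lebesgue almost every contracting $d\times d$ matrix $M$ with $|\det M|>1/2$, the attractor $A_M$ has non-empty interior. In the plane this is true
\begin{itemize}
\item for almost every pair of real eigenvalues $\la_1,\la_2\in(-1,1)$ with $|\la_1\la_2|>1/2$;
\item for almost every complex eigenvalue $\la$ with $2^{-1/2}<|\la|<1$.
\end{itemize}
\end{thm}

We deduce this from a statement about measures.

\begin{thm}\label{thm:density}
Let $\D\subset\R^d$ be finite and let $\om_0,\om_1,\dots$ be independent random elements of $\D$ with a common distribution $p$. For almost every contracting $M$ with $|\det M|>\max p$, the law $\mu$ of $\sum_{j\ge0}M^j\om_j$ is absolutely continuous with a H\"older continuous density.
\end{thm}

\begin{rmk}
If $|\det M|<\max p$, then $\mu$ cannot have a bounded density, because a translate of $M^n(\operatorname{supp}\mu)$ has mass at least $(\max p)^n$. Exceptional matrices do occur: for $\D=\{\pm u\}$ the measure is singular when $M^{-1}$ has a Pisot eigenvalue (see \cite{So22}).
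\end{rmk}

Much is known when $M$ is conformal. For Bernoulli convolutions, Solomyak \cite{So95} obtained an $L^2$ density for almost every $\la>1/2$ and a continuous one for almost every $\la>2^{-1/2}$. Shmerkin \cite{Sh19} obtained a density in every $L^q$, $q<\infty$, for almost every $\la>1/2$. For the complex case see \cite{SX,SS}. For non-conformal diagonal matrices, the dimension of $\mu$ has been determined in great generality by Rapaport and Ren \cite{RR} and Rapaport \cite{Ra}, and Solomyak \cite{So22} proved power Fourier decay for almost all real eigenvalues. We know of no earlier proof that $A_M$ has even positive measure for almost every $M$ with $|\det M|>1/2$, for any $d\ge2$.

Our second result allows different linear parts. By a \emph{diagonal map} of $V=\R^{d_1}\times\C^{d_2}$ we mean coordinatewise multiplication by an element of $V$. Determinants are always taken over $\R$.

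\begin{thm}\label{thm:diagonal}
Suppose that no two of $u_1,\dots,u_n\in V$ agree in any coordinate. For almost every tuple of contracting diagonal maps $M_1,\dots,M_n$ with $\sum_j|\det M_j|>1$, the attractor of the IFS $\{M_jv+u_j\}_{j=1}^n$ has non-empty interior.
\end{thm}

The closest earlier result is the following.

\begin{thm}[D.-J.~Feng and Z.~Feng \cite{FF}]
If $M_1,\dots,M_n$ are commuting invertible matrices of norm less than $1/2$ with $\sum_j|\det M_j|^2>1$, then the attractor has non-empty interior for almost all translations.
\end{thm}

\begin{rmk}
Feng and Feng conjecture that, under the same bound on the norms, $\sum_j|\det M_j|>1$ is enough. By Theorem~\ref{thm:diagonal} and Fubini's theorem, this is true for almost every diagonal tuple, and for these no bound of $1/2$ is needed.
\end{rmk}

Return to $A_M$. A sequence of signs $(a_j)$ is an \emph{address} of the point $\sum a_jM^ju$, and the points with exactly one address form the \emph{set of uniqueness}. Apart from explicit exceptions, this set has positive dimension \cite{HS2,HS3}. We obtain a bound in the other direction.

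\begin{cor}\label{cor:unique}
For almost every contracting $M$ with $|\det M|>1/2$ there is an open set $O\subset A_M$ such that
\begin{itemize}
\item every $x\in O$ has a continuum of addresses, and the number of their prefixes of length $n$ lies between two positive constant multiples of $(2|\det M|)^n$, the constants depending on $x$;
\item $A_M\setminus O$ has upper box dimension less than $d$.
\end{itemize}
In particular, the boundary of $A_M$ and the set of uniqueness have upper box dimension less than $d$.
\end{cor}

\begin{example}
For almost all bases $\beta_1,\dots,\beta_d>1$ with $\beta_1\cdots\beta_d<2$, there is a ball of vectors $(x_1,\dots,x_d)$ having a simultaneous expansion: one sequence of signs with $x_i=\sum_ja_j\beta_i^{-j}$ for all $i$. The theorem of \cite{HS3} requires $\beta_1\cdots\beta_d\le2^{1/d}$.
\end{example}

The proof has three steps.
\begin{itemize}
\item In Section~\ref{sec:frostman} we bound the mass of small ellipsoids up to a subexponential factor. We do the same for the joint law of the series and its derivative in the eigenvalues.
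\item In Section~\ref{sec:blocks} we look at words whose sums nearly coincide. If the differences of these sums miss certain eigenspaces, then one such word almost determines the corresponding eigenvalues. For typical eigenvalues these words are therefore rare, and they are rarer the more eigenspaces are missed.
\item In Section~\ref{sec:interior} we use this to improve a mass estimate at scales finer than the length of the word. A sparse set of digits, kept aside for the purpose, adds a fixed amount to the exponent in each round. After finitely many rounds the exponent is close enough to optimal for weak Fourier decay to give continuity.
\end{itemize}

Several ideas come from earlier work. Theorem~\ref{thm:frostman} is a non-conformal relative of results of Hochman \cite{Ho}, Shmerkin \cite{Sh19}, and Corso and Shmerkin \cite{CS}. Decompositions into two-point measures were used by Varj\'u \cite{Va}. Disjoint blocks of very different lengths acting at one scale occur in the entropy argument of \cite{OAI}, as presented in \cite{Ra}. The covering of parameters in Section~\ref{sec:blocks} is modelled on the Erd\H os--Kahane argument \cite{PSS}. Splitting off a sparse factor with Fourier decay is due to Shmerkin \cite{Sh14}. We prove all the statements of these kinds that we need.

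\section{Notation}\label{sec:notation}

Let $V=\K_1\times\dots\times\K_r$, where each $\K_i$ is $\R$ or $\C$, and let $d=\dim_\R V$. Products and conjugates in $V$ are taken coordinatewise. Put $\langle x,y\rangle=\sum\Re(x_i\bar y_i)$ and let $B$ be the closed unit ball. For $I\subset\{1,\dots,r\}$, let $E_I$ be the subspace of vectors vanishing outside $I$.

For the sake of Theorem~\ref{thm:diagonal} we let the digits depend on the parameter $z\in V$. Fix $N\ge1$. A \emph{digit} is a map $\om(z)=(\om^{(1)}(z_1),\dots,\om^{(r)}(z_r))$, where $\om^{(i)}$ is a polynomial over $\K_i$ of degree less than $N$. Let $\D$ be a finite set of digits, any two of which have different $i$th polynomials for every $i$. Let $\om_0,\om_1,\dots$ be independent digits with a fully supported distribution $p$. We write $M=M_z$ for multiplication by $\la=z^N$. For Theorems~\ref{thm:interior} and~\ref{thm:density} only $N=1$, that is, constant digits, is needed.

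\begin{thm}\label{thm:tool}
For almost every $z$ such that $0<|z_i|<1$ for all $i$ and $|\det M|>\max p$, the law $\mu$ of $\sum_jM^j\om_j(z)$ has a H\"older continuous density.
\end{thm}

Put
\[
B_t=M^tB,\qquad \chi(I)=-\log\bigl|\det M|_{E_I}\bigr|,\qquad D=-\log|\det M| .
\]
Up to a null set, the parameters in Theorem~\ref{thm:tool} are covered by countably many small closed cubes $\Lambda$, each equipped with a number $s$ and an integer $q\ge3$, such that throughout $\Lambda$:
\begin{itemize}
\item $0<|z_i|<1$ and $D<s<-(1-2/q)\log\max p$;
\item for each $i$, the least distance between the numbers $\om^{(i)}(z_i)$, $\om\in\D$, exceeds $2\sum_{k\ge1}|\la_i|^{kq}$ times the greatest;
\item the maps $z_i\mapsto\la_i^{-q}$ are bi-Lipschitz, and the numbers $\la_i^{-q}$, together with their conjugates when $\K_i=\C$, range over $d$ disjoint compact sets.
\end{itemize}
We fix one such cube. The letters $C$ and $c$ denote positive constants which may change from line to line.

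Split the non-negative integers into $S_0=\{j\equiv0\bmod q\}$, $S_1=\{j\equiv1\bmod q\}$ and the remainder $S_2$. Positions in $S_0$ are \emph{spare}, and the others are \emph{main}. For a word $w=w_0\dots w_{l-1}$, whose letters are digits or blanks counted as $0$, put
\[
\pi(w)=\sum_jM^jw_j(z),\qquad \dot\pi(w)=\sum_jM^j\bigl(jw_j(z)+\dot w_j(z)\bigr).
\]
Here the dot means that $N^{-1}z_i\,d/dz_i$ is applied to the $i$th coordinate. This is differentiation with respect to $\log\la_i$. The map $\pi(w)$ and its derivatives of any fixed order are bounded uniformly in $w$ and $z\in\Lambda$.

For a finite measure $\nu$ on an $n$-dimensional space and a set $\Om$, put
\[
\|\nu\|_\Om=\sup_x\nu(x+\Om).
\]
For a random vector $Y$ we write $\|Y\|_\Om$ for this quantity applied to its law, and $\|Y;\mathcal E\|_\Om=\sup_x\PP(Y\in x+\Om,\ \mathcal E)$ for an event $\mathcal E$. Adding an independent vector does not increase these quantities. Ellipsoids are closed and centred at $0$. If $\Om$ is an ellipsoid, or an ellipsoid plus a subspace, then
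\begin{equation}\label{eq:cover}
\|\nu\|_{R\Om}\le(3R)^n\|\nu\|_\Om\qquad(R\ge1).
\end{equation}
Consequently, if $\Om'\subset\Om$ are ellipsoids and $\nu'$ is supported on $C_0\Om$, then
\begin{equation}\label{eq:submult}
\|\nu*\nu'\|_{\Om'}\le C(n,C_0)\,\|\nu\|_\Om\,\|\nu'\|_{\Om'} .
\end{equation}

Writing the law of $Y$ as a sum of measures amounts to attaching a random \emph{label} to $Y$. We always do this with fresh randomness, so that independent vectors remain independent when we condition on their labels.

\section{The mass of an ellipsoid}\label{sec:frostman}

\subsection{Simplices}

Let $\Om'\subset\Om$ be ellipsoids in a space of dimension $n\ge1$. A \emph{simplex} is a measure $\frac1{n+1}\sum_{k=0}^n\delta_{x_k}$ whose \emph{edges} $v_k=x_k-x_0$ belong to $\Om'$. Vertices may be repeated. The simplex \emph{$R$-spans} a subspace $E$, relative to $(\Om,\Om')$, if
\[
E\cap\Om\subset\Bigl\{\sum_{k=1}^nc_kv_k:|c_k|\le R\Bigr\}+n\Om' .
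\]

Given a class of simplices, any finitely supported measure is a positive combination of simplices from the class plus a measure whose support carries none of them. Indeed, subtract the largest possible multiple of an available simplex and repeat. Each step removes a point from the support. We call this \emph{extraction}.

\begin{lemma}\label{lem:smooth}
For every $n$ and $R$ there is $K=K(n,R)$ with the following property. Let $Z$ be a random vector in $C_0\Om$ with law $\nu_Z$, and put
\[
g(E)=\frac{|E\cap\Om'|}{|E\cap\Om|}\,\|Z\|_{E+\Om'},
\]
where $|\cdot|$ is volume in $E$ and the ratio is $1$ for $E=0$. Let $\Theta$ be a finite positive combination of translates of convolutions of $K$ simplices. Suppose that each of these simplices $R$-spans some subspace $E$ with $g(E)\le g$. Then
\[
\|\Theta*\nu_Z\|_{\Om'}\le Cg\,\|\Theta\|_\Om ,
\]
where $C$ depends only on $n$ and $C_0$.
\end{lemma}

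\begin{proof}
Use the norm with unit ball $\Om'$. Let $h$ be large in terms of $n$ and $R$. Choose $K$ so that among any $K$ simplices there are $h$ whose corresponding edges differ by at most $1/h$.

Let $\nu$ be one of the translated convolutions. Select $h$ such factors, let $v_1,\dots,v_n$ be the edges of one of them, and let $E$ be the subspace it spans. Then $\nu$ is the law of
\[
Y=Y_0+\sum_{k=1}^nN_kv_k+e,
\]
where $(N_0,\dots,N_n)$ is multinomial with $h$ trials and equal probabilities, $Y_0$ is independent of it, $|e|\le1$ and $|Y-Y_0|\le h$.

Outside an event of probability $p_h\le2(n+1)\exp(-2h^{1/3})$, all the $N_k$ are within $h^{2/3}$ of $h/(n+1)$. For such values, changing each $N_k$ by at most $n(R+1)$ while keeping their sum changes the probability by a factor $1+O_{n,R}(h^{-1/3})$. Every $u\in E\cap\Om$ is within $2n$ of an integer combination of the $v_k$ with coefficients at most $R+1$. Therefore, for all $y$ and all $u\in E\cap\Om$,
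\[
\nu(y+\Om')\le2\nu\bigl(y+u+(2n+3)\Om'\bigr)+p_h\,\nu\bigl(y+(2h+2)\Om'\bigr).
\]

Put $y=x-Z$, and average over $Z$ and over $u$ uniform in $E\cap\Om$. For fixed $Y$, consider the event $Y+Z-u\in x+(2n+3)\Om'$. It is impossible unless $Y\in x+C\Om$. It confines $Z$ to a translate of $E+(2n+3)\Om'$, and then $u$ to a translate of $E\cap(4n+6)\Om'$. So its probability is at most $Cg$. Summing over the components $\nu$ and using \eqref{eq:cover}, we get
\[
\|\Theta*\nu_Z\|_{\Om'}\le Cg\|\Theta\|_\Om+p_h(6h+6)^n\|\Theta*\nu_Z\|_{\Om'} .
\]
For large $h$ the last coefficient is at most $1/2$.
\end{proof}

It will be essential that $C$ does not depend on $R$ or $K$.

\subsection{Separated series}

Fix $\rho\in(0,1)$, $s>0$ and an integer $H\ge2$. A \emph{separated series} in a space $W$ consists of ellipsoids $\Om_t$ and independent, finitely valued random vectors $Y_t$, $t\ge0$, with the following properties. We write $Y_\cI=\sum_{t\in\cI}Y_t$.
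\begin{enumerate}
\item[(i)] $H^{-1}\Om_t\subset\Om_{t+1}\subset\rho\,\Om_t$ and $Y_t\in H\Om_t$.
\item[(ii)] $\|Y_{[a,a+l)}\|_{U+\Om_{a+Hl}}\le He^{-sl}$ for all $a\ge0$, $l\ge1$ and all hyperplanes $U\subset W$.
\end{enumerate}
These properties are preserved by a shift of time and by passing to a quotient of $W$. Put
\[
\gamma(\cI)=\prod_{t\in\cI}\max\bigl(e^{-s},\,|\Om_{t+1}|/|\Om_t|\bigr).
\]

\begin{thm}\label{thm:frostman}
We have $\|Y_{[0,m)}\|_{\Om_m}\le e^{o(m)}\gamma([0,m))$, uniformly over all separated series with given $\rho$, $s$, $H$ and $n=\dim W$.
\end{thm}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Let $E$ be a line. Up to a constant, the volume of an ellipsoid is the length of its section by $E$ times the volume of its image in $W/E$. The inductive hypothesis for $W/E$ therefore gives, uniformly in $E$ and $t$,
\begin{equation}\label{eq:line}
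\frac{|E\cap\Om_{t+L}|}{|E\cap\Om_t|}\,\|Y_{[t,t+L)}\|_{E+\Om_{t+L}}\le e^{o(L)}\gamma([t,t+L)).
\end{equation}

Let $\Phi(m)\le e^{sm}$ be the supremum of $\|Y_{[0,m)}\|_{\Om_m}/\gamma([0,m))$ over all the series in question. By \eqref{eq:submult}, $\Phi(m+m')\le C\Phi(m)\Phi(m')$, so $\Delta=\lim m^{-1}\log\Phi(m)$ exists. Suppose that $\Delta>0$.

Fix $\eta\in(0,1)$ with $H^{2n\eta}\le e^{\Delta/4}$, and put $\eta'=\eta/(4H)$. Take a large integer $L$, then $K=K(n,H^{2L})$, an integer $G\ge4K/\eta$ and an even integer $b\ge2H/\eta$. Let $l_0$ tend to infinity through multiples of $L$, and put $l_j=b^jl_0$ and $m=l_{G+1}$. For $1\le j\le G$, divide $[0,m/2)$ into intervals of length $l_j$. These are the \emph{blocks} of generation $j$.

\smallskip\noindent\emph{Step 1: labels.}
The \emph{test times} of a block $\cI=[a,a+l)$ are the multiples of $L$ in $[a+(1+\eta)l,\,a+Hl)$. We go through them in increasing order and attach a label $+$ or $-$ to $Y_\cI$ at each. At time $t$, for each history of earlier labels, take the part of the law of $Y_\cI$ with that history. Extract from it the simplices with $x_1=\dots=x_n$ and
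\[
x_1-x_0\in\Om_{t+L}\setminus\Om_{t+2L}.
\]
The extracted part is labelled $+$ and the remainder $-$. Each extracted simplex $H^{2L}$-spans a line relative to $(\Om_t,\Om_{t+L})$.

Call $\cI$ \emph{poor} if it receives at most $\eta l/L$ pluses. Fix a poor history, and let $\Sigma$ be the support of the corresponding measure. If the label at $t$ is $-$, then two points of $\Sigma$ whose difference is in $\Om_{t+L}$ have their difference in $\Om_{t+2L}$. So the part of $\Sigma$ in a translate of $\Om_{t+L}$ is covered by $C=C(n)$ translates of $\Om_{t+2L}$. If the label is $+$, then $CH^{nL}$ translates suffice. It follows that the part of $\Sigma$ in a translate of $\Om_{a+l}$ is covered by $O_L(C^{Hl/L}H^{2n\eta l})$ translates of $\Om_{a+Hl}$.

By (ii), each of these has mass at most $He^{-sl}\le H\gamma(\cI)$. There are at most $2^{Hl/L}$ histories. If $L$ is so large that $(2C)^{H/L}\le e^{\Delta/4}$, then
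\[
\|Y_\cI;\ \cI\text{ is poor}\|_{\Om_{a+l}}=O_L\bigl(e^{\Delta l/2}\gamma(\cI)\bigr).
\]
Applying \eqref{eq:submult} before and after $\cI$, we obtain
\begin{equation}\label{eq:poor}
\|Y_{[0,m)};\ \cI\text{ is poor}\|_{\Om_m}\le e^{\Delta m-\Delta l/2+o(m)}\gamma([0,m)).
\end{equation}

\smallskip\noindent\emph{Step 2: many pluses at one time.}
All test times lie in $[0,m)$. Divide this interval into \emph{windows} of length $l_0$. A block \emph{serves} a window if it has a test time there. A block of generation $j$ serving $[a_0,a_0+l_0)$ is contained in
\[
(a_0-Hl_j,\ a_0-\eta l_j/2).
\]
These intervals are disjoint for different $j$. Thus the blocks serving a window are pairwise disjoint, they precede the window, and there are at most $HG$ of them.

Call a time \emph{active} if at least $K$ blocks receive a plus at that time. If no block is poor, there are at least $G\eta m/(2L)$ pluses in all. Inactive times account for at most $Km/L\le G\eta m/(4L)$ of them. So there are at least $\eta'm/L$ active times, and some window contains at least $\eta'l_0/L$ of them. Call such a window \emph{busy}.

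\smallskip\noindent\emph{Step 3: a busy window.}
Fix a window $[a_0,a_0+l_0)$. For a multiple $t$ of $L$ in $[a_0,a_0+l_0]$, let $k_t$ be the number of active times in $[a_0,t)$, and define a measure by
\[
\Theta_t(\,\cdot\,)=\mathbb E\bigl[e^{\Delta Lk_t}\,\mathbf 1\{Y_{[0,t)}\in\cdot\,\}\bigr].
\]
For $t$ in the window, write $\Theta_t=\Theta_t^++\Theta_t^-$ according to whether $t$ is active or not. Then $\Theta_{t+L}$ is the convolution of $e^{\Delta L}\Theta_t^++\Theta_t^-$ with the law of $Y_{[t,t+L)}$.

Condition on the labels of the serving blocks up to and including time $t$. This fixes $k_t$ and whether $t$ is active, and the sums over these blocks remain independent. Hence Lemma~\ref{lem:smooth} applies to $\Theta^+_t$, with $g$ given by \eqref{eq:line}. For $\Theta_t^-$ we use \eqref{eq:submult} and $\Phi(L)=e^{\Delta L+o(L)}$. The result is
\[
\|\Theta_{t+L}\|_{\Om_{t+L}}\le e^{\Delta L+o(L)}\gamma([t,t+L))\,\|\Theta_t\|_{\Om_t}.
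\]
The term $o(L)$ does not depend on $K$ or $G$, so we may assume that $L$ was chosen to make it at most $\eta'\Delta L/2$. Iterate across the window. If the window is busy, the final weight is at least $e^{\eta'\Delta l_0}$. Using \eqref{eq:submult} once more, we get
\begin{equation}\label{eq:busy}
\|Y_{[0,m)};\ \text{the window is busy}\|_{\Om_m}\le e^{\Delta m-\eta'\Delta l_0/2+o(m)}\gamma([0,m)).
\end{equation}

By Step 2, the events in \eqref{eq:poor} and \eqref{eq:busy} cover the probability space. Their number and the ratio $m/l_0$ stay fixed as $l_0\to\infty$. Hence $\Phi(m)\le e^{(\Delta-c)m}$ for arbitrarily large $m$, a contradiction.
\end{proof}

\subsection{The series and its derivative}

We return to the setting of Section~\ref{sec:notation}. Property (ii) comes from the following lemma.

\begin{lemma}\label{lem:dioph}
For almost every $z\in\Lambda$ there is $C$ such that, for every $l\ge1$ and every affine hyperplane in $V\times V$, at most $C$ words $w\in\D^l$ have $(\pi(w),\dot\pi(w))$ within distance $C^{-l}$ of that hyperplane.
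\end{lemma}

\begin{proof}
This is proved in Section~\ref{sec:appendix}.
\end{proof}

\begin{cor}\label{cor:frostman}
For almost every $z\in\Lambda$ there is $c_1>0$ with the following property. Let $S$ be a union of at least $q-2$ residue classes modulo $q$. Let $w$ be the random word of length $l$ with $w_j=\om_j$ for $j\in S$ and blanks elsewhere. Then
\begin{align}
\|\pi(w)\|_{B_l}&\le e^{-Dl+o(l)},\label{eq:frost}\\
\|(\pi(w),\dot\pi(w))\|_{B_l\times(U+B_l)}&\le e^{-(D+c_1)l+o(l)},\label{eq:frost2}
\end{align}
uniformly over hyperplanes $U\subset V$.
\end{cor}

\begin{proof}
Put $\widetilde M(x,y)=(Mx,M(x+y))$ and $\Om_0=\{|x|^2+\eps^2|y|^2\le1\}$. For small $\eps$ we have $\widetilde M\Om_0\subset\rho\,\Om_0$ with some $\rho<1$. Let $\Om_t=\widetilde M^t\Om_0$. Let $Y_t=\widetilde M^t(\om_t,\dot\om_t)$ for $t\in S$, and $Y_t=0$ otherwise. Then $Y_{[0,l)}=(\pi(w),\dot\pi(w))$.

Each choice of the digits in $S\cap[a,a+l)$ has probability at most $Ce^{-sl}$. Replacing the blanks by a fixed digit only translates the sum. So Lemma~\ref{lem:dioph} shows that this is a separated series when $H$ is large.

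In the quotient by $0\times V$ the ellipsoids become $B_t$, and their volume ratios equal $e^{-D}>e^{-s}$. Theorem~\ref{thm:frostman} gives \eqref{eq:frost}. In the quotient by $0\times U$ the ratios are at most $\rho e^{-D}$, as one sees by taking sections along the line $0\times(V/U)$. Since $B_l\times B_l\subset Cl\,\Om_l$, we get \eqref{eq:frost2} with $c_1=\min(s-D,-\log\rho)$.
\end{proof}

\section{Blocks of digits for typical parameters}\label{sec:blocks}

In this section $l\le m$ are integers, and $P$ is the law of a word of length $l$ with random digits at the main positions and blanks at the spare ones. We write $\sigma^aw=w_a\dots w_{l-1}$, and $P_a$ for the law of this suffix.

\subsection{Resonant words}

Fix $I\subset\{1,\dots,r\}$, numbers $\eta,\ka,\tau\in(0,1)$ and an integer $L_1\ge1$. Given a word $w$ and $0\le a<l$, put $k=m-a$. For suffixes $u$ in the support of $P_a$ define
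\[
f_u=\pi(u)-\pi(\sigma^aw),\qquad \cN(R)=\{u:|M^{-k}f_u|\le R\}.
\]
We call $w$ \emph{$I$-resonant at $z$} if there exist
\begin{itemize}
\item unit vectors $\zeta^i\in V$, $i\in I$, whose $i$th coordinates satisfy $|\zeta^i_i|\ge\ka$, and
\item a set $\cT\subset[0,l)$ of at least $(1-\eta)m/L_1$ integers, all congruent modulo $L_1$,
\end{itemize}
such that the following holds for every $a\in\cT$. The set $\cG$ of tuples $(u_1,\dots,u_d)\in\cN(1)^d$ with
\begin{equation}\label{eq:tuple}
|\det(\dot f_{u_1},\dots,\dot f_{u_d})|\ge\ka,\qquad
|\langle\zeta^i,M^{-k}f_{u_j}\rangle|\le\tau\quad(i\in I,\ 1\le j\le d)
\end{equation}
satisfies
\begin{equation}\label{eq:many}
P_a^{\otimes d}(\cG)\ge\ka\,P_a(\cN(2))^d .
\end{equation}
This is a semialgebraic condition on $z$, so it defines a measurable set.

\begin{lemma}\label{lem:resonant}
Given $\eta$ and $\ka$, for every sufficiently large $L_1$ there is $\tau$ such that the following holds. For almost every $z\in\Lambda$, all large $m$, all $l\le m$ and all $I$,
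\[
P(w\text{ is $I$-resonant at }z)\le e^{-\chi(I)m+(s+2)\eta m}.
\]
\end{lemma}

\begin{proof}
We may assume that $I\ne\varnothing$. We fix $w$ and cover the parameters at which it is resonant. In this proof $C$ and $c$ are uniform over $\Lambda$ and do not depend on $\eta,\ka,\tau,L_1$. The constants in $O(\cdot)$ may depend on these four numbers.

Divide $\Lambda$ into $O(m^d)$ cubes of side at most $1/m$. Fix one, and let $M_*$ be the matrix at its centre. On this cube each $|\la_i|^k$, $k\le m$, varies by a bounded factor. Fix the coordinates of $z$ outside $I$. Fix the set $\cT$, for which there are $O(2^{m/L_1})$ choices. Finally, confine each $\zeta^i$ to a set of diameter $\tau$, for which there are $O(1)$ choices.

A \emph{$k$-box} is a translate of $M_*^k(B\cap E_I)$. Any $k$-box is covered by $Ce^{sL_1}$ boxes of level $k+L_1$. We claim that if $a=m-k\in\cT$ and $k$ exceeds a bound independent of $m$, then $C/\ka$ such boxes cover the resonant parameters in it.

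It suffices to treat a translate of $cM_*^k(B\cap E_I)$ with $c$ small. Let $z,z'$ be resonant parameters in this set. Write $z'=ze^{h/N}$ with $h\in E_I$ small, so that $\la'=\la e^h$. Put $y=M_z^{-k}h$. Then $|y|\le Cc$. Coordinatewise we have $f_u(z')=f_u(z)+h\dot f_u(z)+O(h^2)$. So if $u\in\cN_z(1)$, then
\begin{equation}\label{eq:taylor}
\bigl|M_{z'}^{-k}f_u(z')-M_z^{-k}f_u(z)-y\dot f_u(z)\bigr|\le Ck\max_i|\la_i|^k .
\end{equation}
For large $k$ the right side is at most $\min(\tau,1/2)$. For small $c$ it follows that $\cN_z(1)\subset\cN_{z'}(2)$.

Suppose that $\cG_z$ and $\cG_{z'}$ have a tuple in common. Then \eqref{eq:tuple} and \eqref{eq:taylor} give
\[
|\langle\bar y\zeta^i,\dot f_{u_j}(z)\rangle|=|\langle\zeta^i,y\dot f_{u_j}(z)\rangle|\le4\tau
\]
for all $i\in I$ and all $j$. The vectors $\dot f_{u_j}(z)$ are bounded and their determinant is at least $\ka$ in modulus. Hence $|\bar y\zeta^i|\le C\tau/\ka$, and so $|y_i|\le C\tau/\ka^2$ for all $i\in I$. We choose $\tau$, depending on $\ka$ and $L_1$, so small that this forces $z'-z\in M_*^{k+L_1}B$.

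Now take a maximal family of resonant parameters in our set whose differences lie outside $M_*^{k+L_1}B$. Let $\cN$ be the union of their sets $\cN_z(1)$. Their sets $\cG_z$ are disjoint subsets of $\cN^d$. Since $\cN\subset\cN_z(2)$ for each of them, \eqref{eq:many} shows that each $\cG_z$ has measure at least $\ka P_a(\cN)^d>0$. The family thus has at most $1/\ka$ members, which proves the claim.

Let $k$ run through the residue class modulo $L_1$ containing $m-\cT$, from its least non-negative value until it exceeds $m$. The claim applies to all but $\eta m/L_1+O(1)$ of the steps. Including the choices of $\cT$ and of the $\zeta^i$, we have used
\[
O\bigl((2C/\ka)^{m/L_1}e^{s\eta m}\bigr)=O\bigl(e^{(s+1)\eta m}\bigr)
\]
boxes, provided that $L_1$ is large. Each has volume at most $Ce^{-\chi(I)m}$ in $E_I$, where $\chi$ may be evaluated at any point of the cube. Integrate over the other coordinates, sum over the cubes and average over $w$. This gives
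\[
\int_\Lambda e^{\chi(I)m}P(w\text{ is $I$-resonant at }z)\,dz=O\bigl(m^de^{(s+1)\eta m}\bigr).
\]
The lemma follows from Markov's inequality and the Borel--Cantelli lemma.
\end{proof}

\subsection{Decomposition of a block}

\begin{prop}\label{prop:block}
For almost every $z\in\Lambda$ and every $\eta_0>0$ there is $\delta\in(0,1)$ such that, for all integers $L\ge1$ and all $\theta>0$, there is $R$ with the following property. Let $m$ be large, let $(1-\delta)m\le l\le m$ and let $\alpha\le D$. Then the law $\vt$ of $\pi(w)$ under $P$ is a sum of four measures $\vt_1,\dots,\vt_4$ such that
\begin{enumerate}
\item $\vt_1$ is a positive combination of simplices, each of which $R$-spans some $E_J$ with $\chi(J)\ge\alpha$, relative to $(B_{m-L},B_m)$;
\item $\vt_2(x+B_m)\le\theta\,\vt(x+4B_m)$ for all $x$;
\item $\|\vt_3\|_{B_m}\le Ce^{-(D+\delta)m}$;
\item $\vt_4$ has total mass at most $e^{-(D-\alpha-\eta_0)m}$.
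\end{enumerate}
\end{prop}

\begin{proof}
Let $z$ satisfy Corollary~\ref{cor:frostman}, and also Lemma~\ref{lem:resonant} for all rational $\eta,\ka$ and all permitted $L_1$. Fix a rational $\eta\in(0,1)$ with $(s+3)\eta\le\eta_0$. Put $R_0=\|M^{-L}\|$ and $R=2dR_0/\tau$. The constants $\delta$ and $\tau$ will be chosen in Steps 3 and 4, and neither choice depends on $R$.

\smallskip\noindent\emph{Step 1: the four parts.}
Extract from $\vt$ the simplices described in (1). This gives $\vt_1$ and a remainder $\vt'$. Tile $V$ by half-open cubes of diameter $1$, and call their images under $M^m$ \emph{cells}. For a cell $\cC$ put $\cC^*=\cC+2B_m$.

Let $\vt_2$ be the restriction of $\vt'$ to the cells with $\vt'(\cC)\le\theta'\vt(\cC^*)$. A translate of $B_m$ meets boundedly many cells, so (2) holds when $\theta'$ is a small constant multiple of $\theta$. Let $\vt_3$ be the restriction of $\vt'$ to the other cells with $\vt'(\cC)\le e^{-(D+\delta)m}$. Then (3) holds. What is left is $\vt_4$, and it lives on cells with
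\begin{equation}\label{eq:cell}
\vt'(\cC)>\theta'\vt(\cC^*)\quad\text{and}\quad\vt'(\cC)>e^{-(D+\delta)m}.
\end{equation}

Fix such a cell. Lift the normalised restriction of $\vt'$ to $\cC$ to a probability measure $\nu$ on words with $\nu\le P/\vt'(\cC)$. We shall find $I$ with $\chi(I)>D-\alpha$ such that the $I$-resonant words have $\nu$-measure at least $1/2$. Then
\[
\vt'(\cC)\le2P(\pi(w)\in\cC,\ w\text{ is $I$-resonant}),
\]
and summing over cells and over $I$ gives (4) by Lemma~\ref{lem:resonant}.

\smallskip\noindent\emph{Step 2: the vectors $\zeta^i$.}
The set $\Sigma=M^{-m}(\cC\cap\operatorname{supp}\vt')$ has diameter at most $1$. Pick $x_0\in\Sigma$. Choose $v_1,\dots,v_d\in\Sigma-x_0$ such that every element of $\Sigma-x_0$ is a combination of them with coefficients in $[-1,1]$. For this, take a basis of the span of $\Sigma-x_0$ of maximal volume and add zero vectors. Let $J$ be the set of $i$ for which $E_{\{i\}}\cap R_0B$ is contained in the convex body
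\[
\Bigl\{\sum c_kv_k:|c_k|\le2R_0/\tau\Bigr\}+B .
\]
The simplex with vertices $M^mx_0$ and $M^m(x_0+v_k)$ then $R$-spans $E_J$. It is carried by the support of the remainder, so $\chi(J)<\alpha$.

Let $I$ be the complement of $J$. Then $\chi(I)>D-\alpha$. For $i\in I$, separating a point from the convex body gives a unit vector $\zeta^i$ with
\[
1+\frac{2R_0}\tau\sum_k|\langle\zeta^i,v_k\rangle|\le R_0|\zeta^i_i| .
\]
Therefore
\begin{equation}\label{eq:flat}
|\zeta^i_i|\ge1/R_0,\qquad|\langle\zeta^i,x-x'\rangle|\le\tau\quad(x,x'\in\Sigma).
\end{equation}

\smallskip\noindent\emph{Step 3: the derivatives are spread out.}
Let $L_0$ be large, and choose $\eps_0\in(0,1)$ with $\eps_0B\subset B_{L_0}$. We consider the $\lfloor l/L_0\rfloor$ multiples $a\ge0$ of $L_0$ with $a+L_0\le l$. For a prefix $v$ of length $a$, let $\nu_v$ be the conditional law of the suffix under $\nu$. Call $v$ \emph{degenerate} if, with $\nu_v$-probability at least $1/2$, the vector $\dot\pi(u)$ is within $\eps_0$ of some fixed affine hyperplane.

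Let $u'$ consist of the first $L_0$ letters of the suffix $u$. Since $\pi(vu)\in\cC$, the vector $\pi(u')$ lies in a translate of $CB_{L_0}$ determined by $v$. By \eqref{eq:frost}, this event has $P_a$-probability at most $e^{-DL_0+o(L_0)}$. So the relative entropy of the law of $u'$ under $\nu_v$, with respect to its law under $P_a$, is at least $DL_0-o(L_0)$.

If $v$ is degenerate, then with $\nu_v$-probability at least $1/2$ the vector $\dot\pi(u')$ also lies in a fixed translate of $U+CL_0B_{L_0}$, where $U$ is a hyperplane. By \eqref{eq:frost2} and \eqref{eq:cover}, the two conditions together have $P_a$-probability at most $e^{-(D+c_1)L_0+o(L_0)}$. The relative entropy is then at least $(D+c_1/2)L_0-o(L_0)$.

By \eqref{eq:cell}, the relative entropy of $\nu$ with respect to $P$ is at most $(D+\delta)m$. Let $\beta$ be the $\nu$-probability that the prefix is degenerate, averaged over $a$. The chain rule gives
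\[
(D+\delta)m\ge\lfloor l/L_0\rfloor\bigl((D+c_1\beta/2)L_0-o(L_0)\bigr).
\]
We fix $L_0$ and $\delta$, depending only on $z$ and $\eta$, so that this implies $\beta\le\eta/10$ for large $m$. We also require $\delta\le\eta/10$.

\smallskip\noindent\emph{Step 4: resonance.}
Write $[v]$ for the set of words with prefix $v$. If $\nu[v]>0$, put
\[
\Gamma(v)=\frac{P([v]\cap\pi^{-1}\cC^*)}{\vt'(\cC)\,\nu[v]} .
\]
For each $a$, the $\nu$-expectation of $\Gamma$ is at most $1/\theta'$, by \eqref{eq:cell}. Call $a$ \emph{good} for $w$ if the prefix $v$ of $w$ of length $a$ is not degenerate and $\Gamma(v)\le10/(\eta\theta')$. The expected proportion of times which are not good is at most $\eta/5$. Hence, for large $m$, with $\nu$-probability at least $1/2$ there are at least $(1-\eta)m/L_0$ good times. If $L_1$ is a multiple of $L_0$, at least $(1-\eta)m/L_1$ of them lie in one residue class modulo $L_1$. These form $\cT$.

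Let $a$ be good for a word $w\in\operatorname{supp}\nu$. Choose $u_1,\dots,u_d$ independently according to $\nu_v$. They belong to $\cN(1)$, and they satisfy the second condition in \eqref{eq:tuple} by \eqref{eq:flat}. Given $u_1,\dots,u_{j-1}$, the distance from $\dot f_{u_j}$ to the span of $\dot f_{u_1},\dots,\dot f_{u_{j-1}}$ exceeds $\eps_0$ with probability at least $1/2$. So the determinant is at least $\eps_0^d$ in modulus with probability at least $2^{-d}$.

If $u\in\cN(2)$, then $\pi(vu)\in\cC^*$. Thus $P[v]P_a(\cN(2))\le P([v]\cap\pi^{-1}\cC^*)$, and
\[
\nu_v\le\frac{P[v]}{\vt'(\cC)\,\nu[v]}\,P_a\le\frac{\Gamma(v)}{P_a(\cN(2))}\,P_a .
\]
It follows that \eqref{eq:many} holds, and that $w$ is $I$-resonant, for any positive rational
\[
\ka<\min\bigl(1/R_0,\ \eps_0^d,\ (\eta\theta'/20)^d\bigr).
\]
We fix such a $\ka$, then a sufficiently large multiple $L_1$ of $L_0$, and finally the $\tau$ given by Lemma~\ref{lem:resonant}.
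\end{proof}

\section{Attractors with interior}\label{sec:interior}

\subsection{Scales finer than the length of the word}

Fix $z$ satisfying Corollary~\ref{cor:frostman} and Proposition~\ref{prop:block}. For $a\le t$ put
\[
X(a,t)=\sum_{j<a}M^j\om_j+\sum_{j\in S_0\cap[a,t)}M^j\om_j,\qquad F(a,t)=\|X(a,t)\|_{B_t}.
\]
Thus after position $a$ only the spare digits are kept. Call $\alpha\in[0,D)$ \emph{admissible} if there is $\eps\in(0,1)$ such that
\[
F(a,t)\le e^{-Da-\alpha(t-a)+o(t)}
\]
as $t\to\infty$, uniformly for $(1-\eps)t\le a\le t$.

\begin{prop}\label{prop:boot}
Every $\alpha\in[0,D)$ is admissible.
\end{prop}

\begin{proof}
By \eqref{eq:frost} we have $F(a,t)\le F(a,a)\le e^{-Da+o(a)}$, so $0$ is admissible. Put $c_0=s/q$. It suffices to show that if $\alpha$ is admissible, then so is every non-negative
\[
\alpha'<\beta:=\min(D,\alpha+c_0/2).
\]
Let $\eps$ correspond to $\alpha$. We shall find $L$ and $\eps'>0$ such that
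\begin{equation}\label{eq:rec}
F(a,t)\le e^{-\alpha'L}F(a,t-L)+e^{-Dt}
\end{equation}
whenever $t$ is large and $(1-\eps')t\le a\le t-L$. Then $e^{Da+\alpha'(t-a)}F(a,t)$ increases by at most $1$ from $t-L$ to $t$. It is at most $e^{o(a)}$ for $a\le t<a+L$, so $\alpha'$ is admissible.

Write $X=X(a,t)=X(a,t-L)+Z$, where $Z$ is the sum over the spare positions in $[t-L,t)$. By the choice of $q$, different choices of these digits give values of $Z$ whose $i$th coordinates differ by at least $c|\la_i|^t$, for every $i$. Each choice has probability at most $Ce^{-c_0L}$. Hence $\|Z\|_{E_J+B_t}\le Ce^{-c_0L}$ whenever $E_J\ne V$. In the notation of Lemma~\ref{lem:smooth}, relative to $(B_{t-L},B_t)$, we conclude that
\begin{equation}\label{eq:gain}
g(E_J)=e^{-\chi(J)L}\|Z\|_{E_J+B_t}\le Ce^{-\beta L}\quad\text{if }\chi(J)\ge\alpha-c_0/2 .
\end{equation}

Let $L$ be large. Take $\delta$ and $R$ from Proposition~\ref{prop:block} with $\eta_0=c_0/4$ and $\theta=12^{-d}/4$. Put $K=K(d,R)$ and $\eps'=\eps(\delta/2)^{2K+2}$. For $1\le j\le2K+1$, let $a_j$ be the least multiple of $q$ with $a_j\ge t-\eps(\delta/2)^jt$, and put $m_j=t-a_j$. For large $t$ we have
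\[
(1-\eps)t\le a_1<\dots<a_{2K+1}\le a,\qquad a_{j+1}-a_j\ge(1-\delta)m_j,\qquad m_j\ge\eps't .
\]
For $j\le2K$, let $Y_j$ be the part of $X$ coming from the main positions in $[a_j,a_{j+1})$. Apply Proposition~\ref{prop:block} to $M^{-a_j}Y_j$, with $m=m_j$ and with $\alpha-c_0/2$ in place of $\alpha$. This gives each $Y_j$ a label $1$, $2$, $3$ or $4$. We treat the labels in reverse order.

\smallskip\noindent\emph{Label 4.}
The vector $X(a_j,t)$ is independent of the pair formed by $X-X(a_j,t)$ and the label of $Y_j$. Since $\alpha$ is admissible,
\[
\|X;\ Y_j\text{ has label }4\|_{B_t}\le F(a_j,t)\,e^{-(D-\alpha+c_0/4)m_j}\le e^{-Dt-c_0m_j/4+o(t)} .
\]

\smallskip\noindent\emph{Label 3.}
Applying \eqref{eq:submult} to $X(a_j,a_j)$ and $Y_j$ gives
\[
\|X;\ Y_j\text{ has label }3\|_{B_t}\le CF(a_j,a_j)\,e^{-(D+\delta)m_j}\le e^{-Dt-\delta m_j+o(t)} .
\]
For large $t$, the bounds for labels $3$ and $4$, summed over $j$, total at most $e^{-Dt}/2$.

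\smallskip\noindent\emph{Label 2.}
Conditioning on $X-Y_j$ and using \eqref{eq:cover}, we get
\[
\|X;\ Y_j\text{ has label }2\|_{B_t}\le\theta\|X\|_{4B_t}\le F(a,t)/4 .
\]
By Markov's inequality, the event that at least $K$ of the $2K$ labels equal $2$ contributes at most $F(a,t)/2$.

\smallskip\noindent\emph{Label 1.}
In every remaining case at least $K$ labels equal $1$. The law of $X(a,t-L)$ restricted to this event is a measure $\Theta$ of the kind considered in Lemma~\ref{lem:smooth}. By \eqref{eq:gain}, the event contributes at most $Ce^{-\beta L}F(a,t-L)$.

\smallskip
Adding these bounds gives $F(a,t)\le2Ce^{-\beta L}F(a,t-L)+e^{-Dt}$. Here $C$ does not depend on $L$. So \eqref{eq:rec} holds if $L$ was chosen large enough.
\end{proof}

\subsection{The density}

For $i=1,2$, let $\mu_i$ be the law of $\sum_{j\in S_i}M^j\om_j$. We write $\widehat\nu(\xi)=\int e^{-2\pi\mathrm i\langle\xi,x\rangle}d\nu(x)$. For real eigenvalues the next lemma is contained in \cite{So22}.

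\begin{lemma}\label{lem:fourier}
Let $C_0>1$. For almost every $z\in\Lambda$ there is $c>0$ such that $|\widehat{\mu_1}(\xi)|\le e^{-ck}$ whenever $k$ is large and $1\le|\bar\la^k\xi|\le C_0$.
\end{lemma}

\begin{proof}
This is proved in Section~\ref{sec:appendix}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tool}]
Let $\phi$ be a Schwartz function with $\widehat\phi=1$ on $B$ and $\widehat\phi=0$ outside $2B$. Put $\phi_t=e^{Dt}\phi\circ M^{-t}$ and $\psi_t=\phi_{t+1}-\phi_t$. Then $\widehat{\psi_t}$ is supported where $1\le|\bar\la^t\xi|\le C_0$, with $C_0$ depending only on $\Lambda$. Hence $\psi_t=\psi_t*\phi_{t+k_0}$ for a constant $k_0$. Since $\phi$ decays rapidly, every finite measure $\nu$ satisfies
\[
\|\nu*\psi_t\|_{L^\infty}+\|\nu*\phi_{t+k_0}\|_{L^\infty}\le Ce^{Dt}\|\nu\|_{B_t}.
\]

By \eqref{eq:frost}, $\mu_2*\psi_k$ has $L^\infty$ norm at most $e^{o(k)}$. Its $L^1$ norm is bounded, so its $L^2$ norm is at most $e^{o(k)}$ as well. By Plancherel's theorem and Lemma~\ref{lem:fourier}, the $L^2$ norm of $\mu_1*\mu_2*\psi_k$ decays exponentially. The measures have compact support, and $\int_{|x|>1}|\psi_k|$ decays exponentially. Thus there is $c_2>0$ with
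\[
\|\mu_1*\mu_2*\psi_k\|_{L^1}\le Ce^{-c_2k}.
\]

Choose an admissible $\alpha>D-c_2/2$, with its $\eps$. For large $t$, let $a$ be the least multiple of $q$ with $a\ge(1-\eps)t$. The sum over the main positions $j\ge a$ has law $M^a(\mu_1*\mu_2)$. Let $\mu'$ be the law of the rest of the series. Then $\|\mu'\|_{B_t}\le F(a,t)$, and so
\begin{align*}
\|\mu*\psi_t\|_{L^\infty}&\le\|\mu'*\phi_{t+k_0}\|_{L^\infty}\,\|\mu_1*\mu_2*\psi_{t-a}\|_{L^1}\\
&\le e^{(D-\alpha-c_2)(t-a)+o(t)}\le e^{-c_2\eps t/3}.
\end{align*}
Therefore $\mu*\phi_0+\sum_t\mu*\psi_t$ converges uniformly, and its sum is a density for $\mu$. The $t$th term is exponentially small and has Lipschitz constant at most $C^{t+1}$. Hence the sum is H\"older continuous.
\end{proof}

\subsection{The homogeneous case}

\begin{proof}[Proof of Theorems~\ref{thm:density} and~\ref{thm:interior}]
We may assume that $p$ has full support. The measure $\mu$ depends weakly continuously on $M$. By the Arzel\`a--Ascoli theorem, the set of contracting $M$ for which it has a H\"older density is $F_\sigma$, and so measurable.

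Almost every matrix has $d$ distinct non-zero eigenvalues. It then equals $gM_zg^{-1}$, where $N=1$, the space $V$ is one of finitely many, and $g:V\to\R^d$ is a linear isomorphism. Where the eigenvalues are distinct, $(g,z)\mapsto gM_zg^{-1}$ is a submersion. For almost every $g$, no two points of $g^{-1}\D$ agree in any coordinate. Theorem~\ref{thm:tool} and Fubini's theorem now give Theorem~\ref{thm:density}.

The support of a probability measure with a continuous density has non-empty interior. Taking $\D=\{\pm u\}$ with equal weights gives Theorem~\ref{thm:interior}. The two planar statements are Theorem~\ref{thm:tool} for $V=\R^2$ with digits $\pm(1,1)$, and for $V=\C$ with digits $\pm1$.
\end{proof}

\subsection{The non-homogeneous case}

\begin{proof}[Proof of Theorem~\ref{thm:diagonal}]
We pass to a homogeneous subsystem, a standard device for commuting maps (compare \cite{Ra}). Identify each $M_j$ with an element of $V$, which we may assume invertible. Containing a given ball is a closed condition on the attractor, so the set of good tuples is measurable.

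For non-negative integers $k_1,\dots,k_n$ with sum $N\ge1$, consider the open condition
\begin{equation}\label{eq:type}
\binom N{k_1,\dots,k_n}\prod_j|\det M_j|^{k_j}>1 .
\end{equation}
If $\sum_j|\det M_j|>1$, the multinomial theorem shows that \eqref{eq:type} holds for some $(k_j)$. It still holds when all the $k_j$ are doubled. So it suffices to treat the tuples satisfying \eqref{eq:type} for one fixed choice of even $k_j$.

Locally, let $z$ be a smooth $N$th root of $\prod_jM_j^{k_j}$, and write $M_j=zs_j$. Then $(s_j)$ lies on the manifold $\prod_js_j^{k_j}=1$, and $(z,(s_j))$ are smooth local coordinates. Fix $(s_j)$. If the word $j_0\dots j_{N-1}$ contains each $j$ exactly $k_j$ times, the corresponding composition of maps is
\[
v\mapsto z^Nv+\sum_{h=0}^{N-1}z^hs_{j_0}\cdots s_{j_{h-1}}u_{j_h}.
\]
If two such words first differ at position $h$, their coefficients of $z^h$ differ in every coordinate. So these translations form a set of digits in the sense of Section~\ref{sec:notation}. With equal weights, \eqref{eq:type} says that $|\det M_z|>\max p$. By Theorem~\ref{thm:tool}, for almost every $z$ the attractor of this subsystem has non-empty interior. It is contained in the original attractor, and Fubini's theorem finishes the proof.
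\end{proof}

\section{Unique addresses and the boundary}\label{sec:unique}

\begin{proof}[Proof of Corollary~\ref{cor:unique}]
Let $f$ be the continuous density for $\D=\{\pm u\}$ with equal weights, and put $O=\{f>0\}$. We work in coordinates in which $M$ is a diagonal map of $V$. For a word $w$ of signs, let $T_w$ be the corresponding composition of the maps $T_\pm$. By continuity, the identity
\[
f(x)=(2|\det M|)^{-n}\sum_{|w|=n}f(T_w^{-1}x)
\]
holds at every point. In particular, $T_w(O)\subset O$.

For $x\in O$, at least $(2|\det M|)^nf(x)/\max f$ words of length $n$ satisfy $T_w^{-1}x\in O$. Each is a prefix of an address of $x$. For large $n$ there are at least two of them, and repeating the argument at the points $T_w^{-1}x$ produces a continuum of addresses. Conversely, the number of words of length $n$ with $x\in T_w(A_M)$ is at most
\[
2^n\mu\bigl(x+M^n(A_M-A_M)\bigr)\le C(2|\det M|)^n .
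\]

Now let $\Sigma=A_M\setminus O$. Choose a ball $y+2\eps B\subset O$, and $R$ with $A_M-A_M\subset RB$. If $x\in\Sigma$ and $w$ is a prefix of length $t$ of an address of $x$, then $T_w(y)+\eps B_t$ lies in $x+RB_t$ and misses $\Sigma+\eps B_t$. Take a maximal disjoint family of sets $x+RB_t$ with $x\in\Sigma$. The corresponding sets $x+3RB_t$ cover $\Sigma+RB_t$. Hence
\[
|\Sigma+\eps B_t|\le\bigl(1-(\eps/3R)^d\bigr)\,|\Sigma+RB_t| .
\]
Since $RB_{t+k}\subset\eps B_t$ for a fixed $k$, the volume of $\Sigma+RB_t$ decays exponentially. As $B_t$ contains a ball of radius $e^{-Ct}$, the upper box dimension of $\Sigma$ is less than $d$.
\end{proof}

\section{Appendix: proofs of Lemmas~\ref{lem:dioph} and~\ref{lem:fourier}}\label{sec:appendix}

\begin{proof}[Proof of Lemma~\ref{lem:dioph}]
We begin with three observations.

\smallskip\noindent(a) For each $l\ge1$, let $\mathcal F_l$ be a family of at most $C^l$ complex-valued polynomials of degree at most $Cl$ in the real coordinates of $z$. Fix $k$. Then for almost every $z\in\Lambda$ there is $C'$ such that
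\[
|\partial^\beta G(z)|\le(C')^l|G(z)|\qquad(l\ge1,\ G\in\mathcal F_l,\ |\beta|\le k).
\]
Indeed, let $g$ be a polynomial of degree at most $n$ in one real variable. If $|g'|>R|g|$ at a point, then that point is within $n/R$ of a complex root. Such points form a set of measure at most $2n^2/R$. Apply this in each variable to the derivatives of $G$, with $R=C_1^l$ for a large $C_1$, and use Fubini's theorem and the Borel--Cantelli lemma. For the finitely many remaining $l$, it suffices to avoid the zeros of the non-zero $G$.

\smallskip\noindent(b) Call a polynomial $f(x)=x^n\sum_{j\ge0}c_jx^j$ \emph{$H$-tame of order $n$} if $|c_0|\ge1/H$ and $|c_j|\le H(1+j)^H|c_0|$ for all $j$. The functions $f/(c_0x^n)$ belong to a compact family of holomorphic functions on the unit disc, all equal to $1$ at $0$. So at each point of a compact subset of the disc, one of their derivatives of bounded order is bounded below, uniformly in $f$. Apply (a) to these functions. We find that if $\mathcal F_l$ consists of $H$-tame polynomials in a single variable $z_i$ or $\bar z_i$, then for almost every $z$ all members of $\mathcal F_l$ have modulus at least $C^{-l}$ at $z$, with $C$ depending on $z$.

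\smallskip\noindent(c) Put $\mathsf D=x\,d/dx$. Let $f_1,\dots,f_k$ be $H$-tame with distinct orders $n_1,\dots,n_k$ and coefficients $c_{a,j}$. Their Wronskian $\det(\mathsf D^{b-1}f_a)_{a,b\le k}$ equals
\[
\sum_{j_1,\dots,j_k\ge0}\ \prod_ac_{a,j_a}\prod_{a<b}(n_b+j_b-n_a-j_a)\;x^{\sum_a(n_a+j_a)} .
\]
Since $|n_b+j_b-n_a-j_a|\le|n_b-n_a|(1+j_1+\dots+j_k)$, it is $H'$-tame of order $\sum n_a$, where $H'$ depends only on $H$ and $k$.

\smallskip
Now consider a set of words of length $l$, and the positions at which two of its words first differ. If there are only $k$ such positions, the set has at most $|\D|^k$ elements. So if the set is larger than a suitable constant, we can greedily choose $2d$ pairs of its words whose first differences occur at distinct positions $n_1,\dots,n_{2d}$ of the same parity, with all sums $n_a+n_b$, $a<b$, distinct. We shall show that the $2d$ corresponding differences of $(\pi,\dot\pi)$ have determinant at least $C^{-l}$ in modulus. These differences are bounded, so they cannot then all lie within $2C_1^{-l}$ of a linear hyperplane when $C_1$ is large. This will prove the lemma.

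List the $z_i$, together with the $\bar z_i$ for $\K_i=\C$, as $x_1,\dots,x_d$. Let $f_{a,j}(x_j)$ be the corresponding coordinate, or conjugate coordinate, of the $a$th difference of $\pi$. These polynomials are uniformly tame, and the order of $f_{a,j}$ lies in $[Nn_a,Nn_a+N)$. Our determinant is a fixed non-zero multiple of the determinant $G$ whose $a$th row is $(f_{a,j},\mathsf Df_{a,j})_{j\le d}$. Laplace expansion gives
\[
G=\sum\pm\prod_{j=1}^dW_{j,e_j}(x_j).
\]
The sum is over ordered partitions $(e_1,\dots,e_d)$ of $\{1,\dots,2d\}$ into pairs, and $W_{j,\{a,b\}}$ is the Wronskian of $f_{a,j}$ and $f_{b,j}$.

Put $k=\binom{2d}2$. For fixed $j$, the $k$ polynomials $W_{j,e}$ are uniformly tame by (c). Their orders are distinct, because the sums $n_a+n_b$ differ by at least $2$. By (c) and (b), for almost every $z$ the $k\times k$ matrix
\[
\mathcal W_j=\bigl(\mathsf D^\beta W_{j,e}(x_j)\bigr)_{0\le\beta<k,\ e}
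\]
has determinant at least $C^{-l}$ in modulus, for all $l$ and all choices of the words. Its entries are bounded, so $\|\mathcal W_j^{-1}\|\le C^l$.

The array of derivatives $\mathsf D_1^{\beta_1}\cdots\mathsf D_d^{\beta_d}G$, $0\le\beta_j<k$, is the image under $\mathcal W_1\otimes\dots\otimes\mathcal W_d$ of a non-zero vector with entries $0,\pm1$. One of these derivatives is therefore at least $C^{-l}$ in modulus. The operators $\partial/\partial x_j$ are constant linear combinations of the real partial derivatives. So (a) gives $|G(z)|\ge C^{-l}$, as required.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fourier}]
This is a form of the Erd\H os--Kahane argument. Let $v$ be the difference of two distinct digits. Its coordinates are bounded away from $0$ on $\Lambda$, and
\[
|\widehat{\mu_1}(\xi)|\le\prod_{j\in S_1}\bigl(1-c\operatorname{dist}(\langle\xi,M^jv\rangle,\mathbb Z)^2\bigr).
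\]
Let $1+qn$ be the largest element of $S_1$ not exceeding $k$. List the numbers $\la_i^{-q}$, with their conjugates when $\K_i=\C$, as $\beta_1,\dots,\beta_d$. The real numbers $u_h=\langle\xi,M^{1+q(n-h)}v\rangle$, $0\le h\le n$, have the form
\begin{equation}\label{eq:seq}
u_h=\sum_{j=1}^dy_j\beta_j^h,\qquad C^{-1}\le\max_j|y_j|\le C .
\end{equation}
Call $z$ \emph{$n$-exceptional} if some real sequence of the form \eqref{eq:seq} has at most $\eps n$ terms at distance more than $\eps$ from $\mathbb Z$. By the Borel--Cantelli lemma, it suffices to show that for small $\eps$ these $z$ have measure exponentially small in $n$.

Let $u,u'$ be two sequences of the form \eqref{eq:seq}, for parameters $z,z'\in\Lambda$. Their difference satisfies a monic linear recurrence of order $2d$ with bounded coefficients. So the nearest integers to $2d$ consecutive terms leave boundedly many possibilities for the nearest integer to the next term, whatever the parameter. If $\eps$ is small and all $2d+1$ terms are within $\eps$ of $\mathbb Z$, they leave only one. Hence the exceptional parameters give rise to at most $C\exp(C\eps\log(1/\eps)n)$ sequences of nearest integers.

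Suppose that $u$ and $u'$ have the same nearest integers, so that $|u_h-u_h'|\le1$ for $h\le n$. Choose $j$ with $|y_j|\ge C^{-1}$. Apply to $u-u'$ the monic polynomial in the shift whose roots are all the $\beta'_i$ and all the $\beta_i$ with $i\ne j$. This leaves only the term in $\beta_j^h$. For $i\neq j$, both $\beta_i$ and $\beta_i'$ are bounded away from $\beta_j$, by the choice of $\Lambda$. We obtain $|\beta_j-\beta_j'|\le C|\beta_j|^{-n}$. Each sequence of integers thus confines the parameter to a set of measure at most $Ce^{-cn}$, with $c$ independent of $\eps$. Taking $\eps$ small completes the proof.
\end{proof}

\section{Open questions}\label{sec:open}

\noindent{\bf 1.} Matrices with a Jordan block form a null set, so Theorem~\ref{thm:interior} says nothing about them. For the $2\times2$ block with eigenvalue $\la\in(0,1)$, interior points exist when $\la>0.832$ \cite{HS2}. Do they exist for almost every $\la>2^{-1/2}$? Our proof uses as many real parameters as there are dimensions.

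\medskip\noindent{\bf 2.} What is the Hausdorff dimension of the set of exceptional eigenvalues in Theorem~\ref{thm:density}? For two digits and real eigenvalues, Pisot numbers show that it is at least $d-1$.

\medskip\noindent{\bf 3.} We have not located the interior points. Is the origin one of them for almost every $M$ with $|\det M|>1/2$? More generally, is the density positive on the whole interior of $A_M$?

\medskip\noindent{\bf 4.} Does Theorem~\ref{thm:diagonal} hold for almost every tuple of contracting matrices, without the assumption that they are diagonal?

\end{document}
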